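\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{paragr}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\coh}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Kb}{\mathrm{K}^b}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Lis}{\mathrm{Lis}}
\DeclareMathOperator{\rk}{rk}
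\DeclareMathOperator{\gr}{gr}

\title{A rational model for $\ell$-adic sheaves of geometric origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Over the algebraic closure of a finite field of odd characteristic, we
construct unconditionally a $\QQ$-linear six-functor formalism with finite
dimensional spaces of morphisms, a perverse $t$-structure, Artin vanishing,
weights and the decomposition theorem. It is made of modules over a motivic
ring spectrum. This spectrum is obtained from $\ell$-adic cohomology by
semi-simplification, and it does not depend on $\ell$. In particular, we get
a tannakian category of mixed motives with rational coefficients over each
function field.
\end{abstract}
\maketitle

\section*{Introduction}

Let $k$ be an algebraic closure of $\mathbf F_p$. Each prime $\ell\neq p$
provides a theory of sheaves on $k$-schemes, and all these theories should
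come from a single one with rational coefficients, Beilinson's mixed motivic
sheaves \cite{Be}. The categories $\DM(X,\QQ)$ have the six operations, but
the motivic $t$-structure on them is conjectural. In characteristic zero,
perverse Nori motives are an unconditional substitute \cite{IM}. They owe
their rational coefficients to Betti cohomology, which has no counterpart
over $k$, because of supersingular elliptic curves. What is known there about
independence of $\ell$ mainly concerns traces of Frobenius, or semi-simple
local systems on one smooth scheme at a time \cite{Dr}.

Cisinski \cite{Ci} has moved the problem to the base field. He proves that
$\ell$-adic sheaves of geometric origin on $X$ are the compact modules over
the pullback to $X$ of the ring spectrum $\QQ_{\ell,k}$ representing
$\ell$-adic cohomology. He also proves that this breaks down in mixed
characteristic, so that these spectra cannot be compared simply by lifting
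them.

We compare them in another way. For $p$ odd, we construct commutative
algebras in $\DM(k,\QQ)$ which do not depend on $\ell$, with morphisms
\[
\cN\longleftarrow\widetilde\cN\longrightarrow\QQ_{\ell,k}
\qquad(\ell\neq p)\,.
\]
The left hand map is a semi-simplification, and it is conservative on compact
modules. Our main result is that the categories $\cD(X)$ of compact
$\cN$-modules have the structure expected from mixed motivic sheaves
(Theorem~\ref{thm:main}). Their spaces of morphisms are finite dimensional
over $\QQ$, and they have a perverse $t$-structure satisfying Artin
vanishing, weight filtrations, and the decomposition theorem. Supersingular
curves cause no contradiction, because $\cD(k)$ is the derived category of a
tannakian category which is not neutral.

The spectrum $\cN$ comes from Andr\'e's motivated cycles \cite{An}, taken
modulo numerical equivalence. There are two difficulties. The first is that,
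in characteristic $p$, Andr\'e's coefficient field is a priori only a subfield
of $\QQ_\ell$. In the first section we prove that it is $\QQ$, and that
intersection numbers do not depend on $\ell$ (Theorem~\ref{thm:rational}).
Following Katz and Messing \cite{KM} and Gabber \cite{Ga}, we use the
Frobenius of a well chosen hypersurface. Here it produces square roots of
intersection numbers, and infinite $2$-divisibility in an adelic torus then
forces rationality. Discriminants of intersection forms and reciprocity laws
have been used for related purposes by Ancona \cite{Anc} and P\'al \cite{Pa}.

The second difficulty is that semi-simplification may lower the rank of a
map, so that no vanishing theorem passes formally from $\QQ_\ell$ to $\cN$.
In the second section we show that the ranks which govern families over a
curve do not drop. The tool is the pair of Lefschetz operators of de Cataldo
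and Migliorini \cite{dCM}. In the third section we deduce the $t$-structure,
and then obtain its finer properties from the Fourier transform.

The resulting picture is the following. Every $k$-scheme of finite type has
canonical Betti numbers, which bound its $\ell$-adic Betti numbers for all
$\ell$ (Proposition~\ref{prop:compare}). We do not prove that they are always
equal. The only possible obstruction is a numerically trivial motivated class
which is non-zero in $\ell$-adic cohomology. The standard conjectures exclude
this, and then all $\ell$-adic formalisms of geometric origin are scalar
extensions of $\cD$. This gives the independence of $\ell$ predicted in
\cite[Rem.~2.11]{Ci}. We do not treat the case $p=2$.

\section{Intersection numbers of motivated classes}

\begin{paragr}
From now on, $p$ is odd and schemes are quasi-projective over $k$. A
\emph{variety} is a smooth, projective and connected scheme. Algebraic classes
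and ample classes have rational coefficients. In this section we omit Tate
twists, we put $\coh^i(X)=\prod_{\ell\neq p}\coh^i(X,\QQ_\ell)$, and we write
$\langle\,,\rangle$ for the Poincar\'e pairing.

By the hard Lefschetz theorem \cite{De}, an ample class $L$ on a variety $X$
is part of an $\mathfrak{sl}_2$-triple, with lowering operator
$\Lambda_L\in\coh^*(X\times X)$. The \emph{motivated classes} on smooth
projective schemes form the smallest family of $\QQ$-vector spaces which
contains the algebraic classes and the $\Lambda_L$, and which is stable under
products, pullbacks and pushforwards. This is the definition of \cite{An},
applied to all $\ell$ at once. Let $\cR\subset\prod_{\ell\neq p}\QQ_\ell$ be
the ring of motivated classes on the point, and let
\[
\Sq=\QQ_{>0}\cdot(\cR^\times)^2\subset\cR^\times .
\]
\end{paragr}

\begin{thm}\label{thm:rational}
We have $\cR=\QQ$.
\end{thm}

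\begin{paragr}\label{par:pairing}
Let $P$ be a variety of dimension $2d+r$, with $r\geq0$, and let $L$ be an
ample class. For $d$-cycles $a,b$, and for a $d$-dimensional subvariety $Z$
with normal bundle $N$, we put
\[
(a,b)_L=\langle L^{-r}a,b\rangle\in\cR\,,\qquad
\nu_L(Z)=\int_Zc(N)(1+L)^{-r}\in\QQ\,.
\]
Pulling back by a finite cover transversal to $Z$ multiplies these numbers by
the degree.

We will use the following covers, after Bloch and Gieseker \cite{BG}. Given an
ample class $B$, embed $P$ in $\PP^m$ by a multiple $eB$, and pull back by a
general map $\PP^m\to\PP^m$ given by forms of degree $e$. We get a finite
cover of $P$ on which $B$ becomes the class of a very ample line bundle. The
inverse images of $P$, and of finitely many given subvarieties of positive
dimension, are again varieties. They are smooth because forms generate
$1$-jets, and connected by the Fulton--Hansen theorem.
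\end{paragr}

\begin{lemma}\label{lemma:blowup}
Assume $d,r\geq1$. Let $\sigma\colon\tilde P\to P$ be the blow-up of $Z$, with
exceptional divisor $E$, and assume that $\tilde L=L-E$ is ample. With
$\nu=\nu_L(Z)$, we have
\[
\big(\nu-(Z,Z)_L\big)\big(\nu+(\sigma^*Z,\sigma^*Z)_{\tilde L}\big)=\nu^2 .
\]
\end{lemma}
\begin{proof}
Let $j\colon E\to\tilde P$ be the inclusion and $\zeta=-E|_E$. Write
$c(N)(1+L)^{-r}=\sum_iq_i$ and $u=\sum_{i<d}q_i\zeta^{d-1-i}$. Then
\[
\sum_ic_i(N)\zeta^{d+r-1-i}=(\zeta+L)^ru+q_d\zeta^{r-1},
\]
and $j_*$ sends the left hand side to $\sigma^*Z$. With
$\epsilon=j_*([\mathrm{pt}]\zeta^{r-1})$ and $\beta=L^{-r}Z$, we get
\[
\tilde L^rj_*u=\sigma^*Z-\nu\epsilon\,,\qquad
\tilde L^r\sigma^*\beta=\sigma^*Z-(Z,Z)_L\,\epsilon\,.
\]
Hence $\tilde L^r$ sends $\nu\sigma^*\beta-(Z,Z)_Lj_*u$ to
$(\nu-(Z,Z)_L)\sigma^*Z$. We conclude by pairing the former class with
$\sigma^*Z$, since $\sigma_*j_*u=0$.
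\end{proof}

Andr\'e's deformation theorem \cite[Thm.~0.5]{An} relies on Hodge theory.
The next lemma replaces it in the case we need.

\begin{lemma}\label{lemma:transport}
Let $P$ be a variety of dimension $2d+1\geq3$, embedded by $L$, such that some
hyperplane section has a non-degenerate double point. For a smooth hyperplane
section $Y$, let $V(Y)\subset\coh^{2d}(Y)$ be the orthogonal of
$\coh^{2d}(P)$. Assume that its rank $b$ is at least $2$. If
$\omega\in\bigwedge^bV(Y)\subset\coh^*(Y^b)$ is motivated, then, for any other
smooth hyperplane section $Y'$, there is a motivated
$\omega'\in\bigwedge^bV(Y')$ with
$\langle\omega',\omega'\rangle=\langle\omega,\omega\rangle$.
\end{lemma}
\begin{proof}
The dual variety is a hypersurface and biduality holds \cite[XVII]{SGA7}, so
that a general pencil through $Y$ is a Lefschetz pencil. Going through a third
section, we may assume that $Y$ and $Y'$ span such a pencil, with base locus
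$B_0$. We argue with one $\ell$ at a time; no constant below will depend on
$\ell$.

The monodromy on $V(Y)$ is irreducible and generated by reflections. Let
$C\to\PP^1$ be the double cover branched at the critical values. On $C$,
vanishing cohomology extends to a lisse sheaf $\cV$ with trivial determinant,
and $\coh^2(C,\cV)=0$ because $b\geq2$. We pull back the pencil to $C$ and blow
up its nodes. This gives a variety $\mathcal Y$ and a map
$\pi\colon\mathcal Y\to C$. Each singular fiber is a transversal union
$\tilde Y_c\cup Q_c$, where $Q_c$ is a smooth quadric and
$Q'_c=\tilde Y_c\cap Q_c$ is a hyperplane section of it. If $\eta$ is the class
of a fiber and $B=B_0\times C$, we have $L=B+2\eta$.

We first split off $\cV$. Define $K'\to\pi_*\QQ_\ell$ as the sum of the
constant complexes given by the classes $L^jx$, with $x\in\coh^i(P)$ primitive
and $i+j\leq2d$, and of the skyscrapers given by the classes with support
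$Q_c^j$, with $1\leq j\leq2d$. These two parts are orthogonal and
non-degenerate for Poincar\'e duality. Hence $K'$ is a direct summand. By the
decomposition theorem and a count of the dimensions of stalks, its orthogonal
is $\cV[-2d]$.

The summand $K'$ is stable under multiplication by $L$ and by $Q_c$. Indeed,
$Q_c$ kills the classes of positive degree coming from $P$. The only other
products to consider are $L^{2d+1-i}x$ and $Q_c^{2d+1}$. They have no
component in $\cV[-2d]$, because of their degree and because
$\coh^2(C,\cV)=0$. The orthogonal is thus stable as well: $L$ and $Q_c$ act on
$\cV$ through elements of $\coh^2(C,\mathcal End\,\cV)$.

We claim that the traces of these elements are integers. The action of $Q_c$
is $\eta\cdot s^ts$, where $s\colon\cV_c\to\coh^{2d}(Q_c)$ is the restriction.
The image of $s$ lies in the line spanned by the primitive class $\delta$ of
the quadric. Extended by zero on $\tilde Y_c$, the class $\delta$ is orthogonal
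to $K'$. It thus belongs to $\cV_c$, where
$\langle\delta,y\rangle=\int_{Q_c}\delta\, s(y)$. So $s^ts$ is the orthogonal
projection on $\delta$, of trace $1$.

The action of $B$ factors through the constant complex $\RG(B_0)$. By
cyclicity, its trace is the supertrace of the following endomorphism of
$\coh^*(B_0)$: pull back to $B$, push forward to $\mathcal Y$, project on
$\coh^*(C,\cV)$, restrict to $B$, and integrate over $C$. A class coming from
$P$ is the restriction of some $x$ coming from $K'$. It is pushed forward to
$(L-2\eta)x$, and is thus killed. A vanishing class $x\in\coh^{2d-1}(B_0)$ is
pushed forward into the orthogonal of $K'$, and comes back as $-2x$. The trace
is therefore twice the rank of the vanishing cohomology of $B_0$. This proves
the claim.

The $b$-fold fiber power of $\mathcal Y$ over $C$ has toroidal singularities.
It has a resolution $W$, obtained by blowing up an ideal supported on the
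singular locus \cite{KKMS}, with a relatively anti-ample exceptional divisor
$E$. Extend $\omega$ to a section of $\det\cV\subset\cV^{\otimes b}$, and let
$\xi\in\coh^{2db}(W)$ be its image. Each component of $E$ is sent into some
$Q'_c$ by one of the projections, and $\cV_c$ restricts to zero on $Q'_c$.
Hence $E\xi=0$. Choose an ample class on $W$ of the form
\[
L_W=\sum_i\mathrm{pr}_i^*\Big(L-\varepsilon\sum_cQ_c\Big)-\varepsilon'E+t\eta\,.
\]
As $\mathcal End\,\cV$ acts on $\det\cV$ through the trace, we get
$L_W\xi=\kappa\,\eta\xi$, with $\kappa\in\QQ$ independent of $\ell$. Now
$\eta\xi$ is the pushforward of $\omega$, and $\dim W=2db+1$. Thus
$\xi=\kappa L_W^{-1}(\eta\xi)$ is motivated. We take for $\omega'$ its
restriction to $Y'^{\,b}$.
\end{proof}

\begin{prop}\label{prop:square}
In the setting of \ref{par:pairing}, assume $d,r\geq1$. Let $Z_0,Z_1$ be
disjoint subvarieties of dimension $d$, with $\nu_j=\nu_L(Z_j)\neq0$ and
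$(Z_0,Z_1)_L=(Z_1,Z_1)_L=0$. For $J\subset\{0,1\}$, let $I_J$ be the ideal of
$Z_J=\bigcup_{j\in J}Z_j$. Assume that there is a line bundle $A$ such that
$L-A$ is ample and all $A\otimes I_J$ are globally generated. Then
\[
\big(\nu_0-(Z_0,Z_0)_L\big)\,\nu_1
\]
belongs to $\Sq$, and is an $\ell$-adic unit for almost all $\ell$.
\end{prop}
\begin{proof}
Taking the product of $P$ and of the $Z_j$ with $\PP^{r-1}$ multiplies all the
numbers involved by $(-1)^{r-1}$. We may thus assume $r=1$. After a finite
cover, we may also assume that $L=A+3B$ with $B$ very ample.

On the blow-up $\tilde P$ of $Z_J$, the line bundle $L-E$ is very ample, and it
generates $2$-jets outside of $E$. A general $Y\in|L\otimes I_J|$ is smooth,
since the normal bundle of $Z_J$ has rank $d+1>d$. For $j\in J$, the projection
of $Z_j$ on $V(Y)$ is the motivated class $v_j=Z_j-(L^{-1}Z_j)|_Y$. These
classes are orthogonal, and
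\[
\langle v_j,v_j\rangle=\nu_j-(Z_j,Z_j)_L
\]
is invertible in $\cR$ by Lemma~\ref{lemma:blowup}. In particular, $b\geq2$.
By the blow-up formula, the orthogonal $V_J$ of the $v_j$ in $V(Y)$ is the
vanishing cohomology of the strict transform of $Y$, which is a hyperplane
section of $\tilde P$.

Consider the two subsets $J$ for which the rank $2m=b-|J|$ of $V_J$ is even.
They are complementary. The monodromy group of $V_J$ is either open in the
orthogonal group or a Weyl group of type $A$, $D$ or $E$
\cite[4.4.1 and 4.4.9]{De}. It therefore contains an element without the
eigenvalues $\pm1$. (In the finite case, take a Coxeter element, or, in type
$D_{2m}$, the product of two negative cycles of lengths $2$ and $2m-2$.) By
\v Cebotarev's theorem, we can choose $Y=Y_J$ over a finite field $\mathbf F_q$
so that $F=q^{-d}\,\mathrm{Frob}$ has no eigenvalue $\pm1$ on $V_J$. We may
also require that $1$ be the only root of unity among the eigenvalues of $F$ on
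$\coh^{2d}(P)$.

The characteristic polynomial of $F$ on $V_J$ is rational and independent of
$\ell$, and its roots have absolute value $1$. Hence $\det(F-F^{-1}|V_J)$ is a
positive rational number. The skew operator $F-F^{-1}$ defines a motivated
class $\theta\in\bigwedge^2V_J$. By the Pfaffian identity, the motivated class
$\omega_J=\theta^m\wedge\bigwedge_{j\in J}v_j$ satisfies
\[
\langle\omega_J,\omega_J\rangle\in
\QQ_{>0}\cdot\prod_{j\in J}\langle v_j,v_j\rangle\,.
\]
Lemma~\ref{lemma:transport} moves our two classes $\omega_J$ into the same
module of rank one. Their scalar product is then an element of $\cR$ whose
square lies in $\QQ_{>0}\cdot\langle v_0,v_0\rangle\langle v_1,v_1\rangle$.
This proves the first assertion.

For almost all $\ell$, the generalized $1$-eigenspace of $F$ in
$\coh^{2d}(Y_J,\ZZ_\ell)/\mathrm{torsion}$ is an orthogonal summand, hence
unimodular. By the weak Lefschetz theorem on $\tilde P$, the quotient of
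$\coh^{2d}(Y_J,\ZZ_\ell)$ by $\coh^{2d}(P,\ZZ_\ell)$ and by the $Z_j$ is
torsion free. The eigenspace is thus spanned by the $Z_j$ and by the
corresponding eigenspace of $P$. Its discriminant is
$\prod_{j\in J}\langle v_j,v_j\rangle$ times a factor independent of $J$. As
$\langle v_1,v_1\rangle=\nu_1$ is rational, the second assertion follows.
\end{proof}

\begin{paragr}
We will need to apply this proposition uniformly to infinitely many numbers.
A \emph{type} consists of a variety $G$, an ample class $h$, an algebraic class
$\alpha$ of codimension $c$ on $G$, and an integer $n$ with $c\leq n\leq2c$. We
put $d=n-c$ and $r=n-2d$. A \emph{test} of this type is a variety $X$ of
dimension $n$, with a map $\phi\colon X\to G$ and a divisor class $L$, such that
$L-\phi^*h$ is ample and $a=\phi^*\alpha$ satisfies $La=0$ in cohomology. Its
\emph{energy} is
\[
(-1)^d\,r!\,n!\,\frac{(a,a)_L}{L^n}\in\cR\,.
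\]
A subset of $\cR$ is \emph{positive} if it consists of energies of tests of one
fixed type. It is \emph{bounded} if it is contained in $S-S'$ for two positive
sets $S$ and $S'$.

Finite covers do not change the energy, and they can make $L-\phi^*h$ very
ample. Replacing $G$ by $G\times\PP^{2n+1}$, we see that any positive set is
computed by \emph{embedded} tests, with $X\subset G$ and $L=h|_X$. (These are
tests for $h/2$.)
\end{paragr}

\begin{lemma}\label{lemma:bounded}
Sums and products of positive sets are positive, and $\QQ\cap[0,C]$ is positive
for all $C>0$. Hence sums and products of bounded sets are bounded. Each
element of $\cR$ forms a bounded set.
\end{lemma}
\begin{proof}
If $La=0$, then $L^{-r}a$ is primitive. It follows that the energy of
$a\times a'$ is the product of the energies. The class $\frac72(E_1-E_2)$ on the
plane blown up at two points, polarized by $9H-4E_1-4E_2$, has energy $1$. So
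does $L^n/n!$, on any variety. Taking products with these tests, we can increase
$d$ or $r$ at will. Given two embedded tests with the same $d\geq1$, the energy
of
\[
a\times\frac{L'^{\,n'}}{n'!}+\frac{L^n}{n!}\times a'
\]
is the sum of their energies. Tests with $X=G=\PP^1$ give all rational squares
in a bounded interval, and we conclude for $\QQ\cap[0,C]$ with sums of four
squares.

Let $w=e^Le^{-\Lambda}e^L$ be the Weyl element. It is self-adjoint and
compatible with products of varieties. We have $\Lambda=wuw$, where $u$ is
$\pm L$ in each degree; this $u$ is algebraic by \cite{KM}. Thus the class of
$\Lambda$ is the image of an algebraic class under the Weyl element of
$X\times X$. Consequently, $\cR$ is spanned by the numbers
$\langle wa,b\rangle$, and even by the $\langle wa,a\rangle$, with $a,b$
algebraic.

For large $N$, the class $a_N=\sum_i(-L)^ia\,H^{N-i}$ on $X\times\PP^N$ is
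killed by $L+H$. So $\langle wa_N,a_N\rangle$ is a rational multiple of an
energy. On the other hand,
\[
\langle wa_N,a_N\rangle
=\pm\sum_i(-1)^i\frac{(N-i)!}{i!}\langle wL^ia,L^ia\rangle\,.
\]
The functions $N\mapsto(N-i)!$ are linearly independent. Hence
$\langle wa,a\rangle$ is a rational linear combination of energies.
\end{proof}

\begin{prop}\label{prop:positive}
For any positive set $S$, there is $\rho_0>0$ with the following properties.
For $x\in S$ and $\rho\in\QQ\cap(0,\rho_0)$, the element $1-\rho x$ belongs to
$\Sq$ and is an $\ell$-adic unit for almost all $\ell$. Moreover, the elements
$x/(1-\rho x)$, for all these $x$ and $\rho$, form a positive set.
\end{prop}
\begin{proof}
We use embedded tests with $d,r\geq1$. Rescaling $S$, we may assume that $h$ is
very ample. A \emph{constant} will be a rational number depending only on the
type.

We first represent $a$ by a subvariety, following Kleiman \cite{Kl}. A
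non-zero multiple of $\alpha$ is the Chern character of a virtual bundle on $G$.
Adding a sum of bundles $\mathcal O(i)$ and twisting, we get a vector bundle
$\mathcal E$ of rank $e\geq c$, with $\mathcal E(-1)$ globally generated. On
$X$, we have $La=a^2=0$. So $c_i(\mathcal E)$ is a constant multiple of $L^i$
for $i\neq c$, and
\[
c_c(\mathcal E)=Ma+M'L^c
\]
with constants $M\neq0$ and $M'$. Let $Z\subset X$ be the degeneracy locus of
$e-c+1$ general sections of $\mathcal E|_X$. Since $2(c+1)>n$, it is isomorphic
to the zero locus of a general section of $\mathcal E\boxtimes\mathcal O(1)$ on
$X\times\PP^{e-c}$. This bundle is a quotient of a sum of very ample line
bundles, so $Z$ is smooth, non-empty and connected \cite{Kl,FL}. In particular,
$M'>0$. The ideal of $Z$ is a quotient of $\bigwedge^{e-c+1}\mathcal E^\vee$.

Let $P=X\times\PP^1$, polarized by $L_t=mL+t\eta$. Here $\eta$ is the class of
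a fiber, $m$ is a large constant integer, and $t>4$ is rational. Put
$Z_0=Z\times\{0\}$, and let $Z_1$ be a general linear section of
$X\times\{1\}$ of dimension $d$. The class $L^c\eta$ is a multiple of
$L_t^{r+1}L^{d-1}\eta$, so it is orthogonal to all multiples of $\eta$ for
$(\,,)_{L_t}$. Hence $(Z_1,Z_j)_{L_t}=0$, and
\[
(Z_0,Z_0)_{L_t}=M^2(a\eta,a\eta)_{L_t}=\frac{M^2\,(a,a)_L}{(r+1)\,m^r\,t}\,.
\]
The description of $Z$ as a zero locus expresses $\nu_0$ as a universal
polynomial in $L$ and the $c_i(\mathcal E)$. So $\nu_0/L^n$ is a constant, as is
$\nu_1/L^n$, and both have the sign $(-1)^d$ for large $m$. If $x$ is the energy
of the test, we obtain
\[
(Z_0,Z_0)_{L_t}/\nu_0=\rho x\,,\qquad\rho=\kappa/t\,,
\]
for a constant $\kappa>0$. Proposition~\ref{prop:square} applies with
$A=(m-1)L+2\eta$. This proves the first assertion, with $\rho_0=\kappa/4$.

Now let $\tilde P$ be the blow-up of $Z_0$, polarized by $\tilde L=L_t-E$. The
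class $ta\eta$ is killed by $\tilde L$, and $\tilde L-\frac12(L+t\eta)$ is
ample. After a base change $\PP^1\to\PP^1$ which is \'etale over $0$, the class
$t\eta$ is the pullback of a point by a map to $\PP^1$. We thus get a test whose
type, given by $G\times\PP^1$ and $\alpha\times\mathrm{pt}$, is independent of
$X$ and $t$. On $\tilde P$, the class $L^c\eta$ is still orthogonal to the
multiples of $\eta$. Lemma~\ref{lemma:blowup} then shows that the energy of this
test is
\[
\frac{(n+1)\,t\,L^n}{m^r\,\tilde L^{n+1}}\cdot\frac{x}{1-\rho x}\,.
\]
Since $0<\tilde L^{n+1}\leq L_t^{n+1}$, the inverse of the first factor is a
rational number in $(0,m^{n+r}]$. We conclude with Lemma~\ref{lemma:bounded}.
\end{proof}

\begin{cor}\label{cor:units}
The ring $\cR$ is contained in the ring $\mathbb A$ of finite adeles away
from $p$. For any bounded set $S$, there is $\rho_0>0$ such that
$1+\rho x\in\Sq$ for $x\in S$ and $\rho\in\QQ$ with $|\rho|<\rho_0$, and such
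that the inverses of all these elements form a bounded set.
\end{cor}
\begin{proof}
By the proposition, energies are adeles, and they span $\cR$. For the second
assertion, we may assume $\rho>0$ and $x=x_1-x_2$, with $x_1,x_2$ in positive
sets. The elements $y=x_1/(1-\rho x_2)$ form a positive set, and
\[
1+\rho x=(1-\rho x_2)(1-\rho^2y^2)(1-\rho y)^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Let $x\in\cR$. Choose an imaginary quadratic field $K=\QQ(\delta)\subset\CC$,
with $\delta^2\in\QQ$, in which $p$ does not split. Let $\mathrm N$ be its norm
and $\TT$ the torus of elements of norm one. We define bounded sets in
$\cR\otimes K$ coordinatewise. By Corollary~\ref{cor:units}, if $y$ stays in a
bounded set of $\cR\otimes K$ and $\rho$ is small, then
$\mathrm N(1+\rho y)\in\Sq$, and $(1+\rho y)^{-1}$ stays bounded.

Call $z\in\TT(\cR)$ \emph{admissible} if there is a closed sector $\Omega$ of
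the unit disk, of positive angle, such that the $(z-\lambda)^{-1}$, for
$\lambda\in\Omega\cap K$, exist and form a bounded set. For small rational
$\rho$, the element
\[
z_\rho=\frac{1+\rho\delta x}{1-\rho\delta x}
\]
is admissible: take the half disk $\operatorname{Re}\lambda\leq0$.

We claim that an admissible $z$ is of the form $g_1z_1^2$, with
$g_1\in\TT(\QQ)$ and $z_1$ admissible. Pick $g\in\TT(\QQ)\cap\Omega$. If $s$ and
$s'$ in $\QQ\cap[0,1]$ are close enough, then
$\mathrm N(z-sg)/\mathrm N(z-s'g)\in\Sq$, and the required distance is uniform.
Going from $0$ to $1$ in finitely many steps, we find
$\mathrm N(z-g)=uy^2$, with $u\in\QQ_{>0}$ and $y\in\cR^\times$. The number $u$
is a local norm from $K$ at all places other than $p$. By reciprocity and
Hasse's theorem, $u=\mathrm N(\gamma)$ for some $\gamma\in K$. Then
\[
z_1=\frac{z-g}{\gamma y}\in\TT(\cR)\,,\qquad
z_1^2=z_1/\bar z_1=-gz\,\bar\gamma/\gamma\,.
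\]
So $z=g_1z_1^2$. The identity
$(z_1-\lambda)^{-1}=g_1(z_1+\lambda)(z-g_1\lambda^2)^{-1}$ shows that $z_1$ is
admissible, which proves the claim.

Therefore $z_\rho$ is a $2^j$-th power in $\TT(\mathbb A)/\TT(\QQ)$ for all $j$.
Let $\TT^0$ be the maximal compact subgroup of $\TT(\mathbb A)$. Its image in
this quotient has finite index, and $\TT^0\cap\TT(\QQ)$ is finite because $p$
does not split. The $2$-adic factor of $\TT^0$ is the product of a pro-$2$-group
and of a finite group. Hence there is an integer $e>0$, independent of $\rho$,
such that
\[
z_\rho^e=g_\rho v_\rho\,,\qquad g_\rho\in\TT(\QQ)\,,\quad v_\rho\in\TT^0,
\]
where the $2$-adic component of $v_\rho$ is $1$.

It follows that $\big((1+\rho\delta\,\iota x_2)/(1-\rho\delta\,\iota x_2)\big)^e$
does not depend on the embedding $\iota\colon\QQ_2\to\CC$. Differentiating at
$\rho=0$, we see that $\iota x_2$ does not either. So $x_2\in\QQ$, and we may
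assume $x_2=0$. Then $g_\rho=1$ and $z_\rho\in\TT^0$. Given $\ell\neq p$, choose
$K$ split at $\ell$. The $\ell$-adic number
$(1+\rho\delta x_\ell)/(1-\rho\delta x_\ell)$ is a unit for all small rational
$\rho$. These $\rho$ are dense in $\QQ_\ell$, which forces $x_\ell=0$.
\end{proof}

\section{Semi-simplification of $\ell$-adic spectra}

\begin{paragr}
Let $\cM$ be the pseudo-abelian rigid category of pure motives built from
motivated correspondences, and $\overline\cM$ its quotient by numerical
equivalence. By Theorem~\ref{thm:rational}, we have $\mathrm{End}(\un)=\QQ$,
and $\overline\cM$ could be defined as well with any single $\ell$. Jannsen's
argument \cite{Ja,AK} shows that $\overline\cM$ is abelian and semi-simple, with
finite dimensional spaces of morphisms. The K\"unneth projectors are algebraic
\cite{KM}. Changing the signs of the symmetry, we get a tannakian category $\cT$
over $\QQ$.

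Bondarko's weight complex \cite{Bo,Ao} gives symmetric monoidal exact functors
of stable $\infty$-categories
\begin{equation}\label{eq:wc}
\DM_c(k,\QQ)\to\Kb(\cM)\to\Kb(\overline\cM)\cong\mathrm D^b(\cT)\,.
\end{equation}
We use cohomological motives. The complex $\RG(X)$ can be represented in degrees
$\geq0$ if $X$ is proper, and in degrees $\leq0$ if $X$ is smooth. The last
equivalence of \eqref{eq:wc} puts the $j$-th K\"unneth component of a term of
degree $a$ in degree $a+j$. We write $\cH^i$ for cohomology in
$\mathrm D^b(\cT)$.

The $\ell$-adic realization factors through the termwise realization
$\coh_\ell$ of $\Kb(\cM)$. Indeed, it lifts to the colimit of the categories of
mixed complexes over finite fields, where Chow motives become pure of weight
zero. Such complexes have no negative extensions, and they are identified with
their cohomology. The two functors thus agree on Chow motives, as symmetric
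monoidal functors, hence everywhere \cite{Ao}.

We pass to ind-objects and apply the right adjoints to the unit. This defines
the commutative algebras $\cN\leftarrow\widetilde\cN\to\QQ_{\ell,k}$. Let
$\cD(X)$ and $\widetilde\cD(X)$ be the $\infty$-categories of compact modules
over the pullbacks of $\cN$ and $\widetilde\cN$ in $\DM(X,\QQ)$. As $\DM(k,\QQ)$
is generated by dualizable objects, we have
\[
\widetilde\cD(k)=\Kb(\cM)\,,\qquad\cD(k)=\mathrm D^b(\cT)\,.
\]
For the same reason, the six operations of \cite{CD} on constructible motives
commute with tensoring by objects of $\DM(k,\QQ)$. So they extend to
$\widetilde\cD$ and $\cD$, together with purity and biduality, and they commute
with extension of scalars. In particular, morphisms in $\cD(X)$ form finite
dimensional $\QQ$-vector spaces. For $\QQ_{\ell,k}$, the same construction gives
the $\ell$-adic sheaves of geometric origin \cite[Prop.~1.3 and 1.6]{Ci}.
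\end{paragr}

\begin{paragr}\label{par:regular}
Fix $\ell\neq p$. For a morphism $u$ of $\Kb(\cM)$, let $\rk u$ and
$\rk_\ell u$ be its ranks on $\cH^*$ and on $\coh^*_\ell$. An endomorphism in
$\cM$ has the same characteristic polynomial on $\cH^i$ and on $\coh^i_\ell$.
For any $u$ in $\cM$, there is $v$ such that $vu$ is numerically an idempotent
of rank $\rk u$. The generalized $1$-eigenspace of $vu$ is then a direct summand
on which $u$ is split injective. Hence $\rk u\leq\rk_\ell u$. Cancelling such
summands, we also see that every complex is isomorphic to a \emph{minimal} one,
whose differentials are numerically trivial.

The \emph{defect} of a complex in degree $a$ is $\rk_\ell d^a-\rk d^a$. It is
non-negative, additive, and invariant under isomorphism. A complex is
\emph{regular} if it has no defect, that is, if $\cH^*$ and $\coh^*_\ell$ have
the same dimension. Direct summands and duals of regular complexes are regular.
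Minimal models show that an endomorphism of a regular complex has the same
characteristic polynomial on $\cH^i$ and on $\coh^i_\ell$. They also show that a
map $u$ between regular complexes satisfies $\rk u\leq\rk_\ell u$, with equality
if and only if its cone is regular.
\end{paragr}

\begin{prop}\label{prop:compare}
The following properties hold.
\begin{itemize}
\item[(i)] The functor $\widetilde\cD(X)\to\cD(X)$ is conservative.
\item[(ii)] For any constructible motive $M$ over $k$ and any $\ell\neq p$,
\[
\sum_i\big(\dim\cH^i(M)-\dim\coh^i_\ell(M)\big)\,t^i\in(1+t)\,\mathbf N[t,t^{-1}]\,.
\]
\item[(iii)] If $\ell$-adic homological equivalence agrees with numerical
equivalence over $k$, then $\widetilde\cN\to\QQ_{\ell,k}$ factors through $\cN$.
If this holds for $\ell$ and $\ell'$, then the coefficient systems
$\mathrm D^b_{gm}(-,\overline\QQ_\ell)$ and
$\mathrm D^b_{gm}(-,\overline\QQ_{\ell'})$ of \cite{Ci} are equivalent, over any
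isomorphism $\overline\QQ_\ell\cong\overline\QQ_{\ell'}$. So are their Weil
versions.
\end{itemize}
\end{prop}
\begin{proof}
Minimal models give (ii), as well as (i) for $X=\mathrm{Spec}\,k$. For general
$X$, apply this case to $\RG(X,\underline{\mathrm{End}}\,M)$. The hypothesis of
(iii) implies the Lefschetz standard conjecture, so that motivated classes are
algebraic in $\ell$-adic cohomology. Then $\coh_\ell$ is a fiber functor on
$\cT$. As $\cT$ is countably generated, any two of its fiber functors over an
uncountable algebraically closed field are isomorphic. The corresponding
algebras are thus isomorphic, and we conclude by \cite[Thm.~2.2]{Ci}. Weil
sheaves are defined from the coefficient system by means of a morphism of
$k$-schemes.
\end{proof}

\begin{paragr}
We now prove that certain ranks do not drop. Let $q\colon W\to B$ be a morphism
from a variety to an integral projective scheme, and let $\eta$ be ample on $B$.
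The perverse filtration on $\coh^*_\ell(W)$ is self-dual, with
\[
\gr\coh^*_\ell(W)=\bigoplus_j\coh^*\big(B,{}^p\coh^j(q_*\QQ_\ell[\dim W])\big).
\]
By \cite[5.4 and 6.2]{BBDG}, these perverse sheaves are semi-simple, and $\eta$
satisfies hard Lefschetz on each summand. Let $\Lambda_\eta$ be the
corresponding lowering operator on $\gr\coh^*_\ell(W)$.
\end{paragr}

\begin{lemma}\label{lemma:limit}
Let $u$ be a motivated endomorphism of degree $2m$ of $\coh^*(W)$ which
preserves the perverse filtration. If $\Lambda_\eta^m\circ\gr u$ has at least $f$
non-zero eigenvalues, counted with multiplicity, then $\rk u\geq f$.
\end{lemma}
\begin{proof}
Let $L$ be ample on $W$. For rational $\varepsilon>0$, let $\Lambda(\varepsilon)$
be the motivated operator attached to $\eta+\varepsilon^2L$. Split the filtration
and conjugate all operators by the automorphism which is $\varepsilon^{-j}$ on
$\gr_j$. The conjugates of $u$, $\eta$ and $\varepsilon^2L$ are polynomials in
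$\varepsilon$, with constant terms $\gr u$, $\gr\eta$ and $\gr L$. By relative
hard Lefschetz, the last two belong to commuting $\mathfrak{sl}_2$-triples. So
the conjugate of $\Lambda(\varepsilon)$ is a rational function of $\varepsilon$,
whose value at $0$ is the sum of the two lowering operators. Hence the conjugate
of
\[
v(\varepsilon)=-\tfrac12\big[[\eta,\Lambda(\varepsilon)],\Lambda(\varepsilon)\big]
\]
has the value $\Lambda_\eta$ at $0$. For general $\varepsilon$, the motivated
endomorphism $v(\varepsilon)^mu$ thus has at least $f$ non-zero eigenvalues.
\end{proof}

\begin{prop}\label{prop:invariants}
Let $g\colon Y\to U$ be smooth and projective, with $U$ smooth and connected,
and let $s\in U(k)$. The image of $\cH^*(Y)\to\cH^*(Y_s)$ is non-degenerate for
the Poincar\'e pairing. Its dimension is that of the monodromy invariants in
$\coh^*_\ell(Y_s)$, and it contains all invariant motivated classes.
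\end{prop}
\begin{proof}
We may assume $Y$ connected. Let $B$ be a projective closure of $U$, of
dimension $m$. By de Jong's theorem, there is $q\colon W\to B$ as above such that
$W_U$ is an alteration of $Y$. Restriction and trace give a map
$\varphi\colon\RG(W)\to\RG(Y)\to\RG(Y_s)$. By weights, it has the same image on
$\cH^*$ as the second arrow. If $f$ is the dimension of the space $I$ of
invariants, we have $\rk\varphi\leq\rk_\ell\varphi\leq f$.

The operator $u=\varphi^t\varphi$ is obtained by restricting to $U$, applying the
endomorphism of $q_*\QQ_\ell|_U$ given by trace and pullback, and multiplying by
the class of $s$ in $\coh^{2m}_c(U)$. It thus preserves the perverse filtration.
The perverse cohomology contains $I\otimes\mathrm{IC}_B$ as a direct summand, and
$\gr u$ is a non-zero multiple of $\eta^m$ on $I\otimes\mathrm{IH}^0(B)$. By
Lemma~\ref{lemma:limit}, $\rk(\varphi^t\varphi)\geq f$. This proves the first two
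assertions. If $z$ is an invariant motivated class, the map $(\varphi,z)$ still
has $\ell$-adic rank $f$, hence rank $f$, whence the last one.
\end{proof}

\begin{prop}\label{prop:vertical}
Let $\pi\colon\mathcal Y\to C$ be a surjective morphism from a variety to a
smooth projective curve. Let $D$ be the fiber at a point $c$, and let $S_c$ be
the sum of the summands of $\pi_*\QQ_\ell$ supported at $c$. The map
\[
\delta_c\colon\RG_D(\mathcal Y)\to\RG(\mathcal Y)\to\RG(D)
\]
satisfies $\rk\delta_c=\rk_\ell\delta_c=\dim S_c$.
\end{prop}
\begin{proof}
The source lies in degrees $\leq0$ and the target in degrees $\geq0$. Both ranks
are thus those of the component of degree $0$, and $\rk\delta_c\leq\rk_\ell\delta_c$.
The decomposition theorem gives $\rk_\ell\delta_c=\dim S_c$.

For the lower bound, let $B$ be the blow-up of $C\times\PP^1$ at $(c,0)$, with
projection $\beta\colon B\to C$. The fiber at $c$ is the union of two
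$(-1)$-curves $\Sigma$ and $\Sigma'$, meeting once. Let $W$ be a variety which is
an alteration of $\mathcal Y\times_CB$, of degree $e$, with projections
$\varpi\colon W\to\mathcal Y$ and $q\colon W\to B$. The operator $\Sigma\varpi^*$
factors through $\RG(D)$, and its transpose $\varpi_*\Sigma$ through
$\RG_D(\mathcal Y)$. So
\[
u=\Sigma\varpi^*\varpi_*\Sigma
\]
factors through $\delta_c$. Since $\beta^*[1]$ is right $t$-exact, $\varpi^*$
respects the perverse filtrations of $\pi$ and $q$. So does its transpose
$\varpi_*$. By Lemma~\ref{lemma:limit}, it is enough to see that
$\varpi_*\Sigma\Lambda_\eta\Sigma\varpi^*$ acts by a non-zero scalar on
$S_c\subset\gr\coh^*_\ell(\mathcal Y)$.

On graded pieces, $\varpi^*$ is induced by maps to semi-simple perverse sheaves.
The pullback $S_c\otimes\QQ_{\ell,\Sigma\cup\Sigma'}[1]$ thus maps through its
largest semi-simple quotient,
$S_c\otimes(\QQ_{\ell,\Sigma}\oplus\QQ_{\ell,\Sigma'})[1]$. Away from the node,
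$\beta$ is smooth, and pulling back to $W$ multiplies the duality pairing by $e$.
Hence this quotient embeds, and the other summands of $\pi_*\QQ_\ell$ have no
component with support $\Sigma$ or $\Sigma'$. Summands with distinct supports are
orthogonal. As $\Sigma$ has degree $-1$ on $\Sigma$ and degree $1$ on $\Sigma'$,
our operator acts on $S_c$ by
\[
e\Big(\frac1{\eta\cdot\Sigma}+\frac1{\eta\cdot\Sigma'}\Big)\neq0\,.\qedhere
\]
\end{proof}

\begin{paragr}
Let $c$ be a point of a smooth curve $C$, and let $\chi=i^*j_*$ be the lax
monoidal functor from motives on $C-\{c\}$ to motives on $c$. We use Ayoub's
nearby motive $\Psi$ \cite[\S\S10--11]{Ay}. It is a symmetric monoidal functor on
constructible motives over $k(C)$, it is compatible with $\ell$-adic realization,
and it receives a monoidal transformation from $\chi$. For given $M$, after
replacing $C$ by a finite cover, there is a fiber sequence
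\begin{equation}\label{eq:monodromy}
\chi M\to\Psi M\xrightarrow{\,N\,}\Psi M(-1)\,.
\end{equation}
The original $\chi M$ is a direct summand of the sum of those attached to the
points of the cover above $c$. If $M=\pi_*\QQ$ with $\pi$ as in
Proposition~\ref{prop:vertical}, then $\chi M$ is the cone of $\delta_c$. Its
differential of degree $-1$ is $\delta_c$, so it has no defect in this degree.
\end{paragr}

\begin{prop}\label{prop:curve}
Let $g\colon Y\to U$ be smooth and projective, with $U$ open in a smooth
projective curve $C$, and let $M=g_*\QQ$. At each point of $C$, the complexes
$\Psi M$ and $\chi M$ are regular. After shrinking $U$, the relative cohomology
$\RG(Y,Y_s)$ is regular for all $s\in U(k)$.
\end{prop}
\begin{proof}
We may assume $Y$ connected. By de Jong's theorem, $M$ is a direct summand of
$\pi_*\QQ|_U$, for some $\pi\colon\mathcal Y\to C$ as in
Proposition~\ref{prop:vertical}.

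We begin with $\Psi M$. Let $z$ be a cycle on $Y$ whose $\ell$-adic class
vanishes on the fibers. Pull it back and extend it to $\mathcal Y$. By the
decomposition theorem, its restriction to $D$ lies in the $\ell$-adic image of
$\delta_c$. Hence $\rk(\delta_c,z)\leq\rk_\ell\delta_c=\rk\delta_c$. So $z$
vanishes in $\cH^*(\chi M)$, and therefore in $\cH^*(\Psi M)$.

Let $b_+$ and $b_-$ be the even and odd total Betti numbers of the fibers. We
apply the previous paragraph to a fiber power of $Y$, taking for $z$ the Young
symmetrizer of the rectangle with $b_++1$ rows and $b_-+1$ columns. Since $\Psi$
is monoidal, the corresponding Schur functor kills $\cH^*(\Psi M)$. The even and
odd dimensions of $\cH^*(\Psi M)$ are thus at most $b_+$ and $b_-$, and $\Psi M$
is regular.

For $\chi M$, we may assume that \eqref{eq:monodromy} holds. Take a minimal model
of $\Psi M$, and let $N^a$ be the component of $N$ on its term of degree $a$. The
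defect of $\chi M$ in degree $a$ is $\rk_\ell N^a-\rk N^a$. For $a<0$, the map
$N^a$ is injective in $\ell$-adic cohomology, by Deligne's bound on the weights
of inertia invariants \cite[1.8.8]{De}. As $\chi M$ has no defect in degree $-1$,
the map $N^{-1}$ is injective in $\overline\cM$. This holds for every $g$.

Let $M'$ be the motive of an elliptic curve with multiplicative reduction at
$c$. The minimal model of $\Psi M'$ has a term $y\neq0$ in degree $1$, and none in
higher degree. So $y$ is killed by $N$ and comes from $\chi M'$. Suppose that
$N^{-j}$ has a non-zero kernel $x$ in $\overline\cM$, with $j>1$. Then
$x\otimes y^{\otimes j-1}$ is non-zero, lies in degree $-1$, and comes from
$\chi(M\otimes M'^{\otimes j-1})$. We have just excluded this. Hence $\chi M$ has
no defect in negative degrees. The duality $(\chi M)^\vee\cong\chi(M^\vee)(1)[1]$
exchanges the defects in degrees $a$ and $-2-a$, so $\chi M$ is regular.

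Over a small open set, $\pi_*\QQ$ is a direct summand of the direct image of a
smooth projective family over a finite cover. So $\chi(\pi_*\QQ)$ is regular at
all points as well. Since
\[
\dim\cH^*(\chi\pi_*\QQ)=2\dim\cH^*(D)-2\rk\delta_c\,,
\]
and similarly for $\coh_\ell$, each $\RG(D)$ is regular.

Shrink $U$ so that $U\neq C$ and $\pi_*\QQ_\ell$ is lisse on $U$, and let $f$ be
the dimension of its invariants. Consider the restriction $\mathrm{res}$ from
$\mathcal Y$ to the union of the fibers over $C-U$. Its $\ell$-adic rank is
$f+\sum_c\dim S_c$. Multiplication by the class $\eta$ of a fiber factors through
$\mathrm{res}$, kills the classes supported on fibers, and has rank at least $f$
by Lemma~\ref{lemma:limit}. Hence
\[
\rk(\mathrm{res})\geq\rk\eta+\sum_c\rk\delta_c\geq\rk_\ell(\mathrm{res})\,.
\]
Thus $\RG_c(\mathcal Y_U)$ is regular, and so are $\RG(\mathcal Y_U)$ and its
summand $\RG(Y)$. By Proposition~\ref{prop:invariants}, the map
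$\RG(Y)\to\RG(Y_s)$ has a regular cone.
\end{proof}

\section{Perverse sheaves with rational coefficients}

We can now prove that $\cD$ behaves like a theory of mixed sheaves. The
\emph{stalks} of $M\in\cD(X)$ are its pullbacks $M_x\in\mathrm D^b(\cT)$ to
closed points. In this section, degrees are those of $\mathrm D^b(\cT)$. For $U$
smooth and connected, let $\Lis(U)\subset\cD(U)$ be the thick subcategory
generated by the $g_*\un\otimes T$, with $g$ smooth and projective and
$T\in\overline\cM$.

\begin{thm}\label{thm:main}
Let $X$ be a quasi-projective $k$-scheme.
\begin{itemize}
\item[(i)] There is a bounded $t$-structure on $\cD(X)$ for which the stalk
functors are $t$-exact and jointly conservative. There is also a bounded and
self-dual perverse $t$-structure, such that $M\in{}^p\cD^{\leq0}(X)$ if and only
if
\[
\dim\{x\mid\cH^{-i}(M_x)\neq0\}\leq i\quad\text{for all $i$.}
\]
\item[(ii)] For $U$ smooth and connected, the first $t$-structure restricts to
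$\Lis(U)$, where its heart is a tannakian category over $\QQ$.
\item[(iii)] For any affine morphism $f$, the functor $f_!$ is left $t$-exact and
$f_*$ is right $t$-exact, for the perverse $t$-structures.
\item[(iv)] If $f\colon Y\to X$ is projective and $Y$ is smooth, then $f_*\un$ is
a direct sum of shifts of simple perverse objects. Every perverse object has
finite length, and has a functorial weight filtration with semi-simple graded
pieces.
\end{itemize}
\end{thm}

\begin{paragr}
Let $\mathcal P(U)$ consist of the direct summands of the objects
$g_*\un\otimes T$ as above. It is stable under sums, tensor products, duals and
pullbacks. Any endomorphism of $g_*\un\otimes T$ lifts to $\widetilde\cD(U)$,
because the weight complex of $Y\times_UY$ has no terms in positive degree. The
$\ell$-adic realization of a lift acts on lisse sheaves. Hence the characteristic
polynomials on the stalks do not depend on the point. In particular, for
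$P\in\mathcal P(U)$, neither does $\dim\cH^i(P_s)$.

Every object of $\cD(X)$ belongs to $\Lis$ on the components of a dense smooth
open subset of $X_{\mathrm{red}}$. This follows from de Jong's theorem; the
inseparable extensions it requires are removed by Frobenius twists.

We say that a dualizable $M\in\cD(U)$ \emph{satisfies} (V) if the following
holds for all $m$: if all stalks of $M$ are in degrees $\geq m$, then so is
$\RG(U,M)$, and the maps $\cH^m(U,M)\to\cH^m(M_s)$ are jointly injective.
\end{paragr}

\begin{lemma}\label{lemma:lisse}
Assume that all objects of $\mathcal P(U)$ satisfy \textup{(V)}. Then $\Lis(U)$
has a bounded $t$-structure for which each stalk functor is $t$-exact and
conservative. The objects of $\mathcal P(U)$ are sums of shifts of simple objects
of the heart, and all objects of $\Lis(U)$ satisfy \textup{(V)}.
\end{lemma}
\begin{proof}
If $P\in\mathcal P(U)$ has zero stalks, then (V) for $P\otimes P^\vee$ gives
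$P=0$. Let $g\colon Y\to U$ be smooth and projective. By
Proposition~\ref{prop:invariants} for $Y\times_UY$, there is an endomorphism of
$g_*\un$ which acts by $i$ on $\cH^i(Y_s)$, for one point $s$. The algebra
$\mathrm{End}(g_*\un)$ is finite dimensional. Taking generalized eigenspaces, we
write $g_*\un$ as a sum of objects whose stalks are concentrated in one degree.

Let $\mathcal S$ consist of the finite sums of shifts of objects of
$\mathcal P(U)$ with stalks in degree $0$. We have just seen that it generates
$\Lis(U)$. By (V), there are no negative extensions between its objects. Let
$u\colon P\to Q$ be in the radical of $\mathcal S$. Then
$\mathrm{tr}(v_su_s)=0$ for all $v\colon Q\to P$ and all $s$. The non-degeneracy
in Proposition~\ref{prop:invariants} gives $u_s=0$, and (V) gives $u=0$. So
$\mathcal S$ is abelian and semi-simple.

By \cite[1.3.13 and 1.3.14]{BBDG}, the closure of $\mathcal S$ under extensions is
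the heart of a bounded $t$-structure on $\Lis(U)$, with the same simple objects
as $\mathcal S$. Each stalk functor is $t$-exact and kills no simple object. It
is thus faithful on the heart, and this implies (V).
\end{proof}

\begin{lemma}\label{lemma:V}
On a smooth connected scheme, every dualizable object satisfies \textup{(V)}.
\end{lemma}
\begin{proof}
We argue by induction on $\dim U$. Property (V) may be checked on a dense open
subset. Indeed, by purity and induction, a smooth stratum of positive codimension
only contributes in degrees $\geq m+2$.

Let $U$ be a curve, and let $P$ be the image of an idempotent $e$ of
$g_*\un\otimes T$, with stalks in degrees $\geq m$. Lift $e$ to an endomorphism
$\tilde e$ in $\widetilde\cD(U)$. It is nilpotent on the $\ell$-adic cohomology
sheaves of degree $<m$. A lisse sheaf has no non-zero section vanishing at $s$.
By the Leray spectral sequence, $\tilde e$ is therefore nilpotent on
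$\coh^i_\ell(\RG(Y,Y_s)\otimes T)$ for $i\leq m$. After shrinking $U$, this
complex is regular by Proposition~\ref{prop:curve}. So $e$ vanishes on its $\cH^i$
for $i\leq m$, which gives (V) for $P$. By Lemma~\ref{lemma:lisse}, (V) holds on
$\Lis(U)$. Shrinking $U$ again, it holds for all dualizable objects.

In general, after shrinking $U$, there is a smooth morphism $f\colon U\to S$ of
relative dimension $1$, with $S$ smooth and $f_!M^\vee$ dualizable. By duality,
$f_*M$ is dualizable, with stalks $\RG(U_t,M)$. We apply the case of curves to the
fibers and the induction hypothesis to $f_*M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, \textup{(i)} and \textup{(ii)}]
The two lemmas provide a $t$-structure on each $\Lis(U)$. Its heart is rigid and
has an exact faithful tensor functor to $\cT$, so it is tannakian over $\QQ$. If
$i$ is an immersion of smooth schemes of codimension $c$, then $i^*$ is $t$-exact
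on $\Lis$, and $i^!=i^*(-c)[-2c]$.

We now argue by noetherian induction. For $U$ dense, open and smooth in
$X_{\mathrm{red}}$, we glue the $t$-structure of $\cD(X-U)$ with that of $\Lis(U)$
\cite[1.4.10]{BBDG}; in the perverse case, the latter is shifted by the dimension
of each component. This defines a $t$-structure on the objects whose restriction
to $U$ lies in $\Lis$. By the properties of $i^*$ and $i^!$, these $t$-structures
are compatible when $U$ shrinks. Their union is $\cD(X)$. The remaining assertions
are checked on strata.
\end{proof}

\begin{paragr}\label{par:fourier}
For the last two assertions we extend scalars to $\QQ(\mu_p)$, which is harmless.
We then have the Artin--Schreier objects $\mathcal L(\varphi)$. If $\varphi$ is a
polynomial of degree $1$ or $2$ in one variable, then
$\cH^0(U,\mathcal L(\varphi))=0$ for all dense open $U\subset\AA^1$, by (V) and
Proposition~\ref{prop:invariants}. Over any base $S$, the Fourier transform
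\[
\mathrm{FT}(M)=\mathrm{pr}_{y!}\big(\mathrm{pr}_x^*M\otimes\mathcal L(xy)\big)[1]
\]
is an auto-equivalence of $\cD(S\times\AA^1)$. Its inverse has the same form, up to
a sign and a twist \cite[1.2.2]{La}.

This functor is perverse $t$-exact. To see it, let $F$ be an object of the
ordinary heart whose support has dimension at most $e$. Consider
$\cH^a_c(\AA^1,F_s\otimes\mathcal L(xy))$. It vanishes for $a>2$, by (V) and
duality. If it is non-zero for some $a\geq1$, then $F_s$ has dense support. For
$a=2$, it is non-zero for only finitely many $y$, because $F_s$ generically has
finite length. So the set of $(s,y)$ where it is non-zero has dimension at most
$e+1-a$, and $\mathrm{FT}$ is right $t$-exact. The same holds for its inverse,
whence the claim.

Let $\Theta\colon\cD(\AA^N\times S)\to\cD(\AA^{2N}\times S)$ be obtained by
applying, in each coordinate $x$ of $\AA^N$, the operation
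\[
M\mapsto\mathrm{FT}\big(\mathrm{pr}^*M[1]\otimes\mathcal L(ux^2)\big),
\]
where $u$ is a new coordinate. It is fully faithful and perverse $t$-exact, and it
commutes with base change in $S$.

If $S$ is a point and $M\neq0$, then $\Theta M$ has dense support. By base change,
it is enough to check this for $N=1$. If it failed, then, for almost all $u\in k$,
Fourier inversion would write $M$ as a sum of shifts of objects
$T\otimes\mathcal L(-ux^2-yx)$. This cannot happen for two values of $u$.
\end{paragr}

\begin{proof}[Proof of Theorem~\ref{thm:main}, \textup{(iii)} and \textup{(iv)}]
Let $M$ be perverse on $\AA^N\times\AA^1$, and let $i$ be the inclusion of
$\AA^N\times\{0\}$. If ${}^p\coh^m(i^*M)\neq0$, then $i^*\Theta M=\Theta i^*M$ has
a non-zero stalk in degree $m-2N$. The stalks of a perverse object on $\AA^{2N+1}$
are in degrees $\geq-2N-1$. Hence $m\geq-1$. For the projection
$f\colon\AA^N\times\AA^1\to\AA^N$, we deduce that $f_!=i^*\,\mathrm{FT}[-1]$ is left
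$t$-exact. Locally on its target, an affine morphism is the restriction to closed
subschemes of a composite of such projections. This proves (iii), the case of
$f_*$ being dual.

For (iv), we first decompose $K=f_*\un\otimes T$, with $T\in\overline\cM$. Pulling
back along a torsor under a vector bundle is fully faithful, and $t$-exact up to a
shift. By Jouanolou's trick and a closed embedding, we may thus assume $X=\AA^N$.
We use the Chow weight structure on motives \cite{Bo}. Since $\mathrm{FT}[-1]$ and
its inverse both preserve weights $\leq0$, they preserve weight zero. So
$\Theta K[-2N]$ is the tensor product of $T$ with the image of a motive of weight
zero.

This has two consequences, for any small enough dense open $U\subset\AA^{2N}$.
First, $\Theta K|_U$ is a shift of an object of $\mathcal P(U)$, hence a sum of
shifts of simple objects. Second, the map
\[
\mathrm{End}(K)=\mathrm{End}(\Theta K)\to\mathrm{End}(\Theta K|_U)
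\]
is surjective. Indeed, if $i$ is the inclusion of the complement, the obstruction
lies in $\mathrm{Hom}(i^*\Theta K,i^!\Theta K[1])$, and the corresponding weight
complex has no terms in positive degree.

Let $K'$ be an indecomposable summand of $K$. By \ref{par:fourier}, $\Theta K'|_U$
is not zero. Its ring of endomorphisms is local, so it is a shift of a simple
object, for all small $U$. The generic fiber of $\Theta$ is $t$-exact and
conservative. Hence $K'$ is a shift of a simple perverse object.

For any $X$, the objects $f_*\un\otimes T$ generate $\cD(X)$ as a thick subcategory
\cite[Cor.~4.4.3]{CD}. So every perverse object has finite length, and every simple
one is of the form $K'[w]$, with $K'$ as above. We call $w$ its weight. By weights
again, $\mathrm{Hom}(K',K''[j])=0$ for $j>0$ and any two such summands. Therefore
$w$ is well defined, and $\mathrm{Ext}^1(P,Q)=0$ if $P$ and $Q$ are simple, with the
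weight of $P$ at most that of $Q$. The weight filtration and the semi-simplicity of
its graded pieces follow \cite[5.3.6]{BBDG}.
\end{proof}

\begin{cor}
For any finitely generated extension $F$ of $k$, there is a tannakian category
$\mathrm{MM}(F)$ over $\QQ$, defined without any choice of a prime. Its objects have
weight filtrations with semi-simple graded pieces. It is the heart of a bounded
$t$-structure on a category which receives a symmetric monoidal exact functor from
$\DM_c(F,\QQ)$. The $i$-th cohomology object of a smooth projective $F$-scheme is
semi-simple, and its dimension is the $i$-th Betti number.
\end{cor}
\begin{proof}
Take the colimit of the categories $\Lis(U)$ over the smooth models $U$ of $F$, and
apply Theorem~\ref{thm:main} and Lemma~\ref{lemma:lisse}.
\end{proof}

\end{document}
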